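\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Classification of Self-Expanders]{Classification of Self-Expanders to the Inverse Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

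\begin{abstract}
In this paper, we classify all properly embedded self-expanders to the inverse mean curvature flow in $\R^{n+1}$, $n\geq2$. No assumption is made on their topology, curvature, symmetry or ends.

We first show that the area of a non-compact self-expander has a limiting distribution at infinity, which is a finite measure on the unit sphere. Secondly, we show that this gives a bijection onto the non-zero measures whose upper $(n-1)$-density is infinite at every point of their support. Thirdly, we show that a flow which fills space, and whose initial area has such a distribution at infinity, converges after rescaling to the corresponding self-expander.
\end{abstract}
\maketitle

\section{Introduction}

In this article, we consider hypersurfaces $\Sigma^{n\geq2}\subset\R^{n+1}$ moving by the inverse mean curvature flow
\begin{equation}\label{eq:Flow}
\left(\frac{\partial F}{\partial t}\right)^\perp=\frac1H\,\nu,
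\end{equation}
where $\nu$ is the outward unit normal and $H=\dv_\Sigma\nu$. A \emph{self-expander} is a solution of
\begin{equation}\label{eq:Expander}
H\ip{F}{\nu}=\gamma
\end{equation}
for a constant $\gamma>0$. It generates the flow $e^{t/\gamma}\Sigma$. Examples in the literature include:
\begin{itemize}
\item round spheres ($\gamma=n$) and cylinders $\Sp^k\times\R^{n-k}$ ($\gamma=k$);
\item the one-ended rotationally symmetric examples of Huisken--Ilmanen \cite{HI97};
\item rotationally symmetric entire graphs for $\gamma<n-1$, due to Daskalopoulos, Huisken and King (see \cite{DH}) and Hui \cite{Hui1};
\item the infinite bottles and other rotationally symmetric cylinders of Drugan--Lee--Wheeler \cite{DLW} (see also \cite{Hui2}).
\end{itemize}

The compact theory is well understood. By Gerhardt \cite{G} and Urbas \cite{U}, closed star-shaped mean-convex hypersurfaces become round under the rescaled flow. Closed self-expanders are round spheres, by \cite{DLW} for \eqref{eq:Flow} and by Kwong--Lee--Pyo \cite{KLP} and Chow--Chow--Fong \cite{CCF} for more general inverse curvature flows. See also Castro--Lerma \cite{CL}.

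Much less is known without compactness. Drugan, Fong and Lee \cite{DFL} proved rotational symmetry of self-expanders with one cylindrical end or two co-axial cylindrical ends, and \cite{CCF} extended this to other speeds. These theorems assume the shape of the ends. Long-time existence of non-compact flows was established by Daskalopoulos--Huisken \cite{DH} for star-shaped graphs of superlinear growth, and by Choi--Daskalopoulos \cite{CD} for convex hypersurfaces whose asymptotic cone is sufficiently degenerate. This leaves two basic questions: what are all the self-expanders, and do they describe non-compact flows as $t\to\infty$?

We answer the first question for properly embedded hypersurfaces, and give a general positive answer to the second. Write $\pi(x)=x/|x|$. The \emph{measure at infinity} of a hypersurface $\Sigma$, for a given $\gamma\in(0,n)$, is the finite measure $\mm_\Sigma$ on $\Sp^n$ defined by
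\begin{equation}\label{eq:Measure}
\int_{\Sp^n}\phi\,d\mm_\Sigma=\lim_{R\to\infty}R^{\gamma-n}\int_{\Sigma\cap B_R(0)}\phi\circ\pi\,d\Hm^n,\qquad\phi\in C(\Sp^n),
\end{equation}
if these limits exist. For a finite non-negative Borel measure $\mm$ on $\Sp^n$, put
\[\mathcal M\mm(\theta)=\sup_{r>0}r^{1-n}\,\mm(B_r(\theta)).\]
We call $\mm$ \emph{admissible} if $\mm\neq0$ and $\mathcal M\mm=\infty$ at every point of $\supp\mm$. From now on, self-expanders are smooth, connected, properly embedded and without boundary.

\begin{theorem}[Main Theorem]\label{thm:Main}
Let $n\geq2$. There are no self-expanders with $\gamma>n$, and those with $\gamma=n$ are round spheres. For each $\gamma\in(0,n)$ we have the following structure, classification and convergence results:
\begin{enumerate}
\item Every self-expander $\Sigma$ has a measure at infinity, which is admissible. It is a radial graph over $\Sp^n\setminus\supp\mm_\Sigma$, and with $C=C(n,\gamma)$,
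\begin{equation}\label{eq:Radius}
C^{-1}\mathcal M\mm_\Sigma(\pi(x))\leq|x|^\gamma\leq C\,\mathcal M\mm_\Sigma(\pi(x))\quad\text{for all }x\in\Sigma
\end{equation}
(see Theorem \ref{thm:Structure}).
\item The map $\Sigma\mapsto\mm_\Sigma$ is a bijection from the set of self-expanders onto the set of admissible measures. If $\mm_{\Sigma_1}\leq\mm_{\Sigma_2}$, then $\Sigma_2$ encloses $\Sigma_1$ (see Theorems \ref{thm:Comparison} and \ref{thm:Existence}).
\item Let $\Sigma_t$, $t\geq0$, be a smooth solution of \eqref{eq:Flow} which fills the exterior of $\Sigma_0$. If $\Sigma_0$ has an admissible measure at infinity, then $e^{-t/\gamma}\Sigma_t$ converges to the self-expander with that measure (see Theorem \ref{thm:Convergence} for the precise sense).
\end{enumerate}
\end{theorem}

An \emph{asymptotic direction} of $\Sigma$ is a limit of $\pi(x_k)$ with $x_k\in\Sigma$ and $|x_k|\to\infty$.

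\begin{corollary}\label{cor:Main}
Let $\gamma\in(0,n)$.
\begin{enumerate}
\item A non-empty closed set $K\subset\Sp^n$ is the set of asymptotic directions of a self-expander if and only if $\Hm^{n-1}(K)=0$. Such a self-expander is diffeomorphic to $\Sp^n\setminus K$.
\item A self-expander has the same symmetries in $O(n+1)$ as its measure at infinity. In particular, it is rotationally symmetric if its asymptotic directions lie on a line.
\item In $\R^3$, every self-expander has genus zero, and its ends correspond to its asymptotic directions. Those with one end are rotationally symmetric, and are unique up to rotation and dilation.
\end{enumerate}
\end{corollary}

For instance, the complement of a Cantor set in $\Sp^2$ and every smooth knot complement in $\Sp^3$ occur as self-expanders, for every $\gamma<n$. We do not treat self-intersecting hypersurfaces, nor the other speeds considered in \cite{CCF}.

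The proofs in \cite{DFL,CCF} apply the maximum principle to Jacobi fields, which requires control of the ends. We use instead the level set formulation of Huisken--Ilmanen \cite{HI01}. The function $V$ equal to $e^{-t}$ on $e^{t/\gamma}\Sigma$ turns out to solve
\begin{equation}\label{eq:PDE}
-\dv\left(V\frac{\nabla V}{|\nabla V|}\right)=\MM\quad\text{in }\R^{n+1},
\end{equation}
where $\MM$ is a measure concentrated on $\{V=\infty\}$. As in Moser's work \cite{Mo}, this is the formal limit as $p\to1$ of the equation $-\Delta_ph=\MM$ with $V=h^{p-1}$. From this point of view \eqref{eq:Radius} is an analogue of the potential estimate of Kilpel\"ainen--Mal\'y \cite{KM}, and Corollary \ref{cor:Main}(1) is an analogue of Evans' theorem on polar sets \cite{Ev}. The main difficulty is uniqueness. Comparison principles for the level set equation are known without data \cite{HI01} and with integrable data \cite{LS}. Here, however, the measure lives exactly where the quotient of two solutions is undefined. We overcome this by a blow-up argument at typical points of the measure.

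\section{Preliminaries}

We write $|A|$ for Lebesgue measure, $B_r$ for an open ball of radius $r$, and $q=(n+1)/n$. A \emph{cut-off function} $\eta$ is Lipschitz, non-negative and compactly supported. The Sobolev inequality means $\|\phi\|_{L^q}\leq C\int|\nabla\phi|$. In this section, constants depend only on $n$.

\begin{definition}
A \emph{potential} is a continuous function $V:\R^{n+1}\to(0,\infty]$, not identically $\infty$ and locally Lipschitz on $\{V<\infty\}$, together with a measurable vector field $\nu$ such that
\[|\nu|\leq1,\qquad\nu\cdot\nabla V=-|\nabla V|\quad\text{a.e. on }\{V<\infty\},\]
and such that $\MM:=\dv X$ is a non-negative measure on $\{V<\infty\}$, where $X:=V\nu$. We write $Z=\{V=\infty\}$. The potential is \emph{pure} if $\inf V=0$ and $\MM=0$ on $\{V<\infty\}$.
\end{definition}

Note that $\nabla V=-|\nabla V|\nu$ a.e. By the product rule,
\begin{equation}\label{eq:divnu}
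\dv\nu=|\nabla\log V|+\MM/V\geq0\quad\text{on }\{V<\infty\}.
\end{equation}
If $\chi$ is piecewise $C^1$, continuous, and zero for large arguments, then testing with $\eta\chi(V)$ gives
\begin{equation}\label{eq:Test}
\int\eta\,\chi'(V)\,V|\nabla V|=\int\eta\,\chi(V)\,d\MM+\int\chi(V)\,X\cdot\nabla\eta.
\end{equation}
We first prove a weak Harnack inequality by the methods of De Giorgi and Moser.

\begin{lemma}\label{lma:Harnack}
Let $V$ be a potential. Then $V\in L^1_\loc$, so $|Z|=0$, and $\log V\in W^{1,1}_\loc$. The distribution $\dv X$ is a non-negative Radon measure on all of $\R^{n+1}$, still denoted by $\MM$. For every ball $B_r$ and measurable $A\subset B_r$,
\begin{equation}\label{eq:Harnack}
\int_{B_r}|\nabla\log V|\leq Cr^n,\quad\int_AV\leq Cr^n|A|^{\frac1{n+1}}\inf_{B_r}V,\quad\MM(B_r)\leq Cr^n\inf_{B_r}V.
\end{equation}
Moreover, for every cut-off function $\eta$,
\begin{equation}\label{eq:Concentration}
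\lim_{T\to\infty}\frac1T\int_{\{T<V<2T\}}\eta\,V|\nabla V|=\int_Z\eta\,d\MM.
\end{equation}
\end{lemma}

\begin{proof}
Put $u_T=\log\min(V,T)$. Taking $\chi(t)=-(1/t-1/T)^+$ in \eqref{eq:Test} gives $\int\eta|\nabla u_T|\leq\int|\nabla\eta|$. Hence $\int_{B_t}|\nabla u_T|\leq Ct^n$ on every ball. By the John--Nirenberg inequality \cite[Theorem 7.21]{GT}, this implies, for some $p=p(n)\in(0,1]$,
\begin{equation}\label{eq:JN}
\int_{B_{2r}}e^{p|u_T-\bar u_T|}\leq Cr^{n+1},
\end{equation}
where $\bar u_T$ is the mean over $B_{2r}$.

Let $\psi$ decrease linearly from $1$ to $0$ on $[\tau',\tau]$, and be constant on either side. Taking $\chi=-\psi$ gives $\tau'\int\eta|\nabla\psi(V)|\leq\int\psi(V)V|\nabla\eta|$. We apply the Sobolev inequality to $\eta\psi(V)$ with $\tau'\to\tau$, and to $\eta(1-\psi(V))$ with $\tau'=\tau/2$. For concentric balls we get
\begin{align}
|B_{t/2}\cap\{V<\tau\}|^{1/q}&\leq Ct^{-1}|B_t\cap\{V<\tau\}|,\label{eq:Sub}\\
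\tau\,|B_{t'}\cap\{V>\tau\}|^{1/q}&\leq\frac C{t-t'}\int_{B_t}\min(V,\tau)\qquad(t'<t).\label{eq:Super}
\end{align}
By \eqref{eq:Sub}, the quantity $a(t)=t^{-n-1}|B_t(x)\cap\{V<\tau\}|$ satisfies $a(t/2)\leq Ca(t)^q$. If $V(x)<\tau$, then $a(t)$ does not tend to $0$ as $t\to0$, so $a(t)\geq\varepsilon(n)>0$ for all $t$.

Suppose $m=\inf_{B_r}V<\infty$. We have just shown that $|B_{2r}\cap\{V<2m\}|\geq\varepsilon r^{n+1}$. So \eqref{eq:JN} gives $\bar u_T\leq\log m+C$, and then $\int_{B_{2r}}V^p\leq Cm^pr^{n+1}$. By \eqref{eq:Super}, such a bound with exponent $p\leq1$ implies, on a slightly smaller ball, that $|\{V>\tau\}|\leq Cr^{n+1}(m/\tau)^{pq}$. It therefore implies the same integral bound with any exponent less than $pq$. After finitely many steps we obtain
\[|B_r\cap\{V>\tau\}|\leq Cr^{n+1}(m/\tau)^q,\]
which gives the second estimate in \eqref{eq:Harnack}. Using large balls we see that $V\in L^1_\loc$, so $m$ is always finite. The first estimate follows by letting $T\to\infty$.

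Finally, let $\psi_T$ decrease linearly from $1$ to $0$ on $[T,2T]$. By \eqref{eq:Test},
\[-\int\psi_T(V)X\cdot\nabla\eta=\int\eta\,\psi_T(V)\,d\MM+\frac1T\int_{\{T<V<2T\}}\eta V|\nabla V|\geq0.\]
Letting $T\to\infty$ shows that $\dv X$ is a non-negative measure and proves \eqref{eq:Concentration}. Also $\MM(B_r)\leq Cr^{-1}\int_{B_{2r}}V\leq Cmr^n$.
\end{proof}

Subtracting a constant from $\chi$, we see that \eqref{eq:Test} holds whenever $\chi$ is constant for large arguments.

\begin{lemma}\label{lma:Upper}
Let $V$ be a potential with $\inf V=0$. For all $x$ and $t>0$,
\begin{equation}\label{eq:Upper}
\inf_{B_t(x)}V\leq C\sup_{r\geq t}r^{-n}\MM(B_r(x)).
\end{equation}
Consequently, with $M\MM(x):=\sup_{r>0}r^{-n}\MM(B_r(x))$,
\begin{equation}\label{eq:TwoSided}
C^{-1}M\MM\leq V\leq C\,M\MM.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau\geq s>0$. Use \eqref{eq:Test} with $\chi$ increasing linearly from $0$ to $1$ on $[\tau,\tau+\delta]$, apply the Sobolev inequality to $\eta\chi(V)$, and let $\delta\to0$. For balls centered at $x$ we get
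\[\tau\,|B_{r/2}\cap\{V>\tau\}|^{1/q}\leq C\Big(\MM(B_r)+\frac1r\int_{B_r\cap\{V>s\}}V\Big).\]
Put $a(r)=s^{-1}r^{-n-1}\int_{B_r\cap\{V>s\}}V$. The layer cake formula gives
\[a(r/2)\leq C_0\big(a(r)+s^{-1}r^{-n}\MM(B_r)\big)^q.\]
Fix $\varepsilon<|B_1|$ with $C_0(2\varepsilon)^q\leq\varepsilon$, and take any $s>\varepsilon^{-1}\sup_{r\geq t}r^{-n}\MM(B_r)$. Since $\inf V=0$, \eqref{eq:Harnack} shows that $a(r)\to0$ as $r\to\infty$. Descending through the radii $2^kt$, we get $a(t)\leq\varepsilon$. Hence $V\leq s$ somewhere in $B_t(x)$, which proves \eqref{eq:Upper}. Let $t\to0$ and use \eqref{eq:Harnack} to get \eqref{eq:TwoSided}.
\end{proof}

\section{Measure at Infinity of a Self-Expander}

Let $w$ be a smooth function on an open set $\Omega\subset\Sp^n$. On the cone over $\Omega$ we define
\begin{equation}\label{eq:V}
V(x)=|x|^{-\gamma}e^{\gamma w(\pi(x))},\qquad\nu=-\nabla V/|\nabla V|.
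\end{equation}
The level sets of $V$ are the dilations of the radial graph $\{e^{w(\theta)}\theta\}=\{V=1\}$. Euler's identity gives $|\nabla V|\ip x\nu=\gamma V$. If $H$ is the mean curvature of the level sets, then
\begin{equation}\label{eq:divX}
\dv(V\nu)=VH-|\nabla V|=\frac V{\ip x\nu}\big(H\ip x\nu-\gamma\big).
\end{equation}
Thus the graph satisfies \eqref{eq:Expander} if and only if $\dv(V\nu)=0$.

For $\gamma<n$ and a finite measure $\mm$ on $\Sp^n$, let $\widehat\mm$ be the measure on $\R^{n+1}$ with no atom at $0$ such that
\[\widehat\mm(\{r\theta:0<r<R,\ \theta\in A\})=R^{n-\gamma}\mm(A).\]
For $\theta\in\Sp^n$ and $r\leq1/2$ we have $C^{-1}r\,\mm(B_{r/2}(\theta))\leq\widehat\mm(B_r(\theta))\leq Cr\,\mm(B_{2r}(\theta))$. The supremum of $r^{-n}\widehat\mm(B_r(\theta))$ over $r\geq1/2$ is comparable to $\mm(\Sp^n)$. Hence, with $C=C(n,\gamma)$,
\begin{equation}\label{eq:Maximal}
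C^{-1}\mathcal M\mm\leq M\widehat\mm\leq C\mathcal M\mm\quad\text{on }\Sp^n.
\end{equation}

\begin{theorem}\label{thm:Structure}
Let $\Sigma$ be a self-expander. Then either $\gamma=n$ and $\Sigma$ is a round sphere, or $\gamma<n$ and Theorem \ref{thm:Main}(1) holds. In the latter case $\Sigma=\{V_\Sigma=1\}$, where $V_\Sigma$ is a pure potential, homogeneous of degree $-\gamma$, with measure $\widehat\mm_\Sigma$.
\end{theorem}

\begin{proof}
We have $\Delta_\Sigma|F|^2=2(n-\gamma)$, and $|F|$ attains its minimum by properness. So $\gamma\leq n$, and if $\gamma=n$ then $|F|$ is constant by the strong maximum principle. Assume $\gamma<n$. Then $|F|$ has no maximum, so $\Sigma$ is non-compact.

By \eqref{eq:Expander} we can choose $\nu$ so that $\ip F\nu>0$. The complement of $\Sigma$ has two components, and $\nu$ always points into the same one. A ray from the origin meets $\Sigma$ transversally, entering that component at each intersection, so it meets $\Sigma$ at most once. Hence $\Sigma=\{e^{w(\theta)}\theta:\theta\in\Omega\}$ with $\Omega$ open. As $\Sigma$ is closed and omits the origin, $w\to+\infty$ at $\partial\Omega$.

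Define $V=V_\Sigma$ by \eqref{eq:V} on the cone over $\Omega$, and by $V=\infty$ elsewhere, including at the origin. By \eqref{eq:divX}, $V$ is a pure potential. Its measure satisfies $\MM(\lambda A)=\lambda^{n-\gamma}\MM(A)$, so $\MM=\widehat\mm$ for a finite measure $\mm$ supported in $K=\Sp^n\setminus\Omega$. By \eqref{eq:TwoSided} and \eqref{eq:Maximal}, $e^{\gamma w}$ is comparable to $\mathcal M\mm$, and $\mathcal M\mm=\infty$ on $K$. Therefore $K=\supp\mm$, the measure $\mm$ is admissible, and \eqref{eq:Radius} holds with $\mm$ in place of $\mm_\Sigma$.

It remains to identify $\mm$. The divergence theorem gives
\begin{equation}\label{eq:Area}
\tau\int_{\{V=\tau\}}\eta\,d\Hm^n=-\int_{\{V<\tau\}}X\cdot\nabla\eta,
\end{equation}
and the right side tends to $\int\eta\,d\widehat\mm$ as $\tau\to\infty$. With $\tau=R^\gamma$, this says that $R^\gamma$ times the area measure of $R^{-1}\Sigma$ converges weakly to $\widehat\mm$. Since $\widehat\mm$ charges neither the origin nor $\Sp^n$, we may test with $(\phi\circ\pi)1_{B_1(0)}$. This gives \eqref{eq:Measure} with $\mm_\Sigma=\mm$.
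\end{proof}

We call $\{V_\Sigma\geq1\}$ the region enclosed by $\Sigma$.

\section{Flux Estimates for Pairs of Potentials}

Let $V_1,V_2$ be potentials. We attach the same subscripts to $\nu$, $X$, $Z$ and $\MM$, and put
\[Q=V_1/V_2,\qquad e=\big(|\nabla\log V_1|+|\nabla\log V_2|\big)(1-\nu_1\cdot\nu_2)\geq0.\]
The quotient $Q$ is continuous on $\{V_1<\infty\}$, and $e=-\nabla\log Q\cdot(\nu_1-\nu_2)$ a.e. For $g\in C_c^\infty((0,\infty))$ define $\Phi(t)=\int g(\lambda)(t-\lambda)^+d\lambda$, $\Psi(t)=t\Phi'(t)-\Phi(t)$, and
\[Y_g=\int g(\lambda)\,(X_1-\lambda X_2)1_{\{Q>\lambda\}}\,d\lambda=\Phi'(Q)X_1-\Psi(Q)X_2.\]
Then $|Y_g|\leq2\|g\|_1V_1$, and $Y_g=0$ where $Q\leq\min\supp g$. If $g\geq0$, then $\Phi,\Psi\geq0$ and $0\leq\Phi'\leq\|g\|_1$. Since $\Phi''=g$ and $\Psi'=tg$, direct computation on $\{V_1<\infty\}$ gives
\begin{align}
\dv Y_g&=\Phi'(Q)\MM_1-\Psi(Q)\MM_2-g(Q)\,QV_1e,\label{eq:Kato}\\
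-Y_g\cdot\nabla V_1&=V_2|\nabla V_1|\big(\Phi(Q)+\Psi(Q)(1-\nu_1\cdot\nu_2)\big).\label{eq:Normal}
\end{align}
The next lemma is a Kato-type inequality across $Z_1$.

\begin{lemma}\label{lma:Kato}
Let $g\geq0$. Then $\dv Y_g$ is a Radon measure on $\R^{n+1}$. It is given by \eqref{eq:Kato} on $\{V_1<\infty\}$, and its restriction $\sigma_g$ to $Z_1$ satisfies $0\leq\sigma_g\leq2\|g\|_1\MM_1$. In particular, $(\dv Y_g)^+\leq2\|g\|_1\MM_1$, and $\DD_g:=g(Q)QV_1e\,dx$ is a locally finite measure on $\R^{n+1}$.
\end{lemma}

\begin{proof}
Denote the right side of \eqref{eq:Kato} by $\mathcal R$, and let $\psi_T$ be as in the proof of Lemma \ref{lma:Harnack}. Testing with $\eta\psi_T(V_1)$ gives
\[-\int\psi_T(V_1)Y_g\cdot\nabla\eta=\int\eta\,\psi_T(V_1)\,d\mathcal R+\frac1T\int_{\{T<V_1<2T\}}\eta\,(-Y_g\cdot\nabla V_1).\]
By \eqref{eq:Normal}, $0\leq-Y_g\cdot\nabla V_1\leq2\|g\|_1V_1|\nabla V_1|$. So by \eqref{eq:Concentration}, every limit point of the last term as $T\to\infty$ lies between $0$ and $2\|g\|_1\int_{Z_1}\eta\,d\MM_1$. The left side converges, and $\Phi'(Q)\MM_1\leq\|g\|_1\MM_1$. By monotone convergence the two negative terms of $\mathcal R$ are locally finite on $\R^{n+1}$, and the lemma follows.
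\end{proof}

\begin{lemma}\label{lma:Strip}
Let $V_1,V_2$ be pure, and let $\Phi\in C_c^\infty((0,\infty))$ be non-negative with support $J$. Then
\[\int\eta\,\Phi(Q)|\nabla\log Q|\leq C(\Phi)\int_{\{Q\in J\}}\big(|\nabla\eta|+\eta e\big).\]
\end{lemma}

\begin{proof}
Take $g=\Phi''$. Then $Y_g$ vanishes unless $Q\in J$, and $\dv Y_g=-g(Q)QV_1e$ on $\{V_1<\infty\}$. Testing with $\eta\,(1/V_1-1/T)^+$ gives
\[\int_{\{V_1<T\}}\eta\,V_1^{-2}(-Y_g\cdot\nabla V_1)\leq C\int_{\{Q\in J\}}\big(|\nabla\eta|+\eta e\big).\]
By \eqref{eq:Normal}, $V_1^{-2}(-Y_g\cdot\nabla V_1)\geq Q^{-1}\Phi(Q)|\nabla\log V_1|-Ce1_{\{Q\in J\}}$. Letting $T\to\infty$ bounds $\int\eta\Phi(Q)|\nabla\log V_1|$. Exchanging $V_1$ and $V_2$ gives the same bound for $\log V_2$.
\end{proof}

We now prove a De Giorgi-type lemma for $Q$. For balls with a fixed center, put
\[I(r,s,\lambda)=\int_{B_r\cap\{V_1>s,\ Q>\lambda\}}V_1.\]

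\begin{lemma}\label{lma:DG}
Given $0<\lambda<\lambda'$, there is $\varepsilon=\varepsilon(n,\lambda'/\lambda)>0$ with the following property. Let $(V_1^j,V_2^j)$ be a sequence of pairs of potentials, and let $r,s>0$. Suppose that either
\begin{enumerate}[(a)]
\item $(\dv Y_g^j)^+(B_r)\to0$ for every $g\geq0$ supported in $[\lambda,\lambda']$, or
\item $(\dv Y_g^j)^-(B_r)\to0$ for every such $g$, and $V_1^j>2s$ on $B_r$.
\end{enumerate}
If $\limsup_jI^j(r,s,\lambda)\leq\varepsilon sr^{n+1}$, then $I^j(r/2,2s,\lambda')\to0$.
\end{lemma}

\begin{proof}
We first work with a single pair. Let $\delta\in(0,1)$ and $r'<r$, and choose $g\geq0$ supported in $[\lambda,e^\delta\lambda]$ with $\int g=1$. We claim that
\begin{equation}\label{eq:Step}
I(r',e^{2\delta}s,e^{5\delta}\lambda)\leq C\delta^{-3}s^{1-q}\mathcal F^q,\qquad\mathcal F:=\mathcal E+\frac{I(r,s,\lambda)}{r-r'},
\end{equation}
where $\mathcal E=(\dv Y_g)^+(B_r)$. If $V_1>s$ on $B_r$, we claim the same with $\mathcal E=(\dv Y_g)^-(B_r)$.

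Let $\eta\leq1$ be supported in $B_r$, equal to $1$ on $B_{r'}$, with $|\nabla\eta|\leq2/(r-r')$. Fix $\tau\geq s$. Let $\chi$ increase linearly from $0$ to $1$ on $[\tau,e^\delta\tau]$, and let $\psi$ decrease linearly from $1$ to $0$ on $[e^{-3\delta}\tau/\lambda,\,e^{-2\delta}\tau/\lambda]$. Test $\dv Y_g$ with $\eta\chi(V_1)$ in the first case, and with $\eta(\chi(V_1)-1)$ in the second. By \eqref{eq:Normal},
\[\int\eta\,\Phi(Q)V_2\,|\nabla\chi(V_1)|\leq C\mathcal F.\]
Where $V_1\geq\tau$ and $\psi(V_2)>0$, we have $Q\geq e^{2\delta}\lambda$, and so $\Phi(Q)V_2\geq V_1-e^\delta\lambda V_2\geq\delta\tau/2$. Writing $\phi=\chi(V_1)\psi(V_2)$, we therefore have
\[\int\eta\,\psi(V_2)|\nabla\chi(V_1)|\leq\frac{C\mathcal F}{\delta\tau},\qquad\int\phi\,|\nabla\eta|\leq\frac{C\mathcal F}\tau.\]
The function $\eta\phi$ has compact support in $\{V_2<\infty\}$, where $\dv\nu_2\geq0$ by \eqref{eq:divnu}. Hence $\int\nu_2\cdot\nabla(\eta\phi)\leq0$, which gives
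\[\int\eta\,\chi(V_1)|\nabla\psi(V_2)|\leq\int\eta\,\psi(V_2)|\nabla\chi(V_1)|+\int\phi\,|\nabla\eta|.\]
Thus $\int|\nabla(\eta\phi)|\leq C\mathcal F/(\delta\tau)$, and the Sobolev inequality yields
\[\big|B_{r'}\cap\{e^{3\delta}\lambda V_2\leq\tau\leq e^{-\delta}V_1\}\big|\leq C\big(\mathcal F/(\delta\tau)\big)^q.\]
Integrating over $\tau\geq s$, we obtain
\[\int_{B_{r'}}\big(e^{-\delta}V_1-\max(s,e^{3\delta}\lambda V_2)\big)^+\leq C\delta^{-q}s^{1-q}\mathcal F^q.\]
Where $V_1>e^{2\delta}s$ and $Q>e^{5\delta}\lambda$, the integrand is at least $(e^{-\delta}-e^{-2\delta})V_1$. This proves \eqref{eq:Step}.

Now fix $\delta$ with $e^{2\delta}\leq2$ and $e^{5\delta}\leq\lambda'/\lambda$. Starting from $s_0=s$ and $\lambda_0=\lambda$, put
\[\delta_k=2^{-k-1}\delta,\quad r_k=(1+2^{-k})r/2,\quad s_{k+1}=e^{2\delta_k}s_k,\quad\lambda_{k+1}=e^{5\delta_k}\lambda_k,\]
and $a_k=s^{-1}r^{-n-1}\limsup_jI^j(r_k,s_k,\lambda_k)$. For each fixed $k$, the error $\mathcal E$ in \eqref{eq:Step} tends to $0$ as $j\to\infty$. Hence $a_{k+1}\leq C(n,\delta)2^{5k}a_k^q$. Since $q>1$, this forces $a_k\to0$ when $a_0$ is small enough. Finally, $I^j(r/2,2s,\lambda')\leq I^j(r_k,s_k,\lambda_k)$ for every $k$.
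\end{proof}

\section{Gradient Estimate and Compactness}

For a smooth positive function $V$ with $\nabla V\neq0$, the equation $\dv(V\nu)=f$ reads
\begin{equation}\label{eq:Viscosity}
\tr\big(P(\nabla V)\nabla^2V\big)+\frac{|\nabla V|^2+f|\nabla V|}V=0,\qquad P(p)=\mathrm{Id}-\frac{p\otimes p}{|p|^2}.
\end{equation}
Viscosity solutions of \eqref{eq:Viscosity} will be tested only by functions with non-zero gradient at the contact point. The following is a version of the local mean curvature bound of \cite{HI01} for continuous solutions. We prove it by the weak Bernstein method of \cite{Ba,CLP}.

\begin{lemma}\label{lma:Gradient}
Let $V\in C(\overline{B_1(0)})$ be a viscosity solution of \eqref{eq:Viscosity} in $B_1(0)$. Suppose $A^{-1}\leq V\leq A$, $f\geq0$ and $\|f\|_{C^{0,1}}\leq A$. Then $V$ is Lipschitz in $B_{1/2}(0)$, with a constant depending only on $n$ and $A$.
\end{lemma}

\begin{proof}
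Let $\Gamma(x)=(1-|x|^2)^{-1}$ and $\varphi(x,y)=L\Gamma(x)|x-y|$. It suffices to show that $V(x)-V(y)\leq\varphi(x,y)$ for $L=L(n,A)$ large. If not, then by uniform continuity the difference attains a positive maximum at some $x\in B_1(0)$ and $y\neq x$. Write $d=|x-y|$, $\omega=(x-y)/d$, $\Gamma=\Gamma(x)$ and $k=L\Gamma$. Then $kd<V(x)-V(y)<A$, so $\Gamma d<A/L$ is small and $y\in B_1(0)$. Put
\[p_1=\nabla_x\varphi=k\omega+Ld\,\nabla\Gamma,\qquad p_2=-\nabla_y\varphi=k\omega.\]
Since $|\nabla\Gamma|\leq2\Gamma^2$, we have $|p_1-p_2|\leq2k\Gamma d\leq k/2$ and $|P(p_1)-P(p_2)|\leq C\Gamma d$.

By the theorem on sums \cite[Theorem 3.2]{CIL}, for each $\epsilon>0$ there are symmetric matrices $A_1,A_2$ such that $(p_1,A_1)$ is a limiting superjet of $V$ at $x$, $(p_2,A_2)$ is a limiting subjet at $y$, and $\mathrm{diag}(A_1,-A_2)\leq\nabla^2\varphi+\epsilon(\nabla^2\varphi)^2$. On a pair of vectors $(a,b)$, the quadratic form $\nabla^2\varphi$ equals
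\[\frac kd|P(\omega)(a-b)|^2+2L(\nabla\Gamma\cdot a)\,\omega\cdot(a-b)+Ld\,\nabla^2\Gamma(a,a).\]
Take $(a,b)=(P(p_1)e_i,P(p_2)e_i)$ and sum over an orthonormal basis $e_i$. Using $|\nabla^2\Gamma|\leq C\Gamma^3$, we find for small $\epsilon$ that
\[\tr(P(p_1)A_1)-\tr(P(p_2)A_2)\leq Ck\Gamma^2d.\]
By the equation, the left side is at least
\[\frac{k^2+f(y)k}{V(y)}-\frac{|p_1|^2+f(x)|p_1|}{V(x)}\geq A^{-2}k^3d-C(k^2+k)\Gamma d.\]
As $k=L\Gamma$ and $\Gamma\geq1$, we get $L^2\leq C(L+1)$, which is false for large $L$.
\end{proof}

In the next lemma the sets $\{V^j=\infty\}$ may become dense, so Lemma \ref{lma:Gradient} can be applied only to the limit.

\begin{lemma}\label{lma:Compact}
Let $V^j$ be potentials such that $\inf_{B_1(0)}V^j$ is bounded and bounded away from $0$. Then the $V^j$ are locally uniformly bounded away from $0$. Along a subsequence,
\[V^j\to V\text{ a.e. and in }L^1_\loc,\qquad\nu^j\overset*\rightharpoonup\nu\text{ in }L^\infty,\qquad\MM^j\rightharpoonup\MM=\dv(V\nu),\]
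and $\log V\in BV_\loc$. Outside $S=\supp\MM$, the function $V$ has a locally Lipschitz representative, and $\nu\cdot\nabla V=-|\nabla V|$ a.e.
\end{lemma}

\begin{proof}
By \eqref{eq:Harnack}, the $V^j$ are locally equi-integrable and locally uniformly bounded away from $0$, and $\log V^j$ is bounded in $W^{1,1}_\loc$. This gives the convergence statements. Fix a ball $B_{2r}$ with closure disjoint from $S$, so that $\MM^j(B_{2r})\to0$.

\emph{Continuity.} Fix $\lambda>1$, and $s>0$ with $V^j>3s$ on $B_{2r}$. For $|h|<r$, the pairs $(V^j(\cdot+h),V^j)$ satisfy hypothesis (a) of Lemma \ref{lma:DG}, by Lemma \ref{lma:Kato}. Moreover
\[\limsup_jI^j(r,s,\lambda)\leq\frac\lambda{\lambda-1}\int_{B_r}|V(\cdot+h)-V|,\]
which tends to $0$ with $h$. So for all small $h$ we have $V(\cdot+h)\leq\lambda^2V$ a.e. in $B_{r/2}$. As $\lambda>1$ is arbitrary and $h$ may be replaced by $-h$, the mollifications of $\log V$ converge uniformly near the center of the ball. Thus $V$ is finite and continuous outside $S$.

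\emph{Viscosity property.} Let $\varphi$ be smooth near $x\notin S$, with $\varphi(x)=V(x)$ and $\nabla\varphi(x)\neq0$. Put $f_\varphi=-\dv(\varphi\nabla\varphi/|\nabla\varphi|)$. If one member of a pair is $\varphi$, with $f_\varphi\,dx$ as its signed measure, and the other is $V^j$, then $\Phi'(Q)$ and $\Psi(Q)$ are Lipschitz near $x$. So \eqref{eq:Kato} holds in a full neighborhood of $x$.

Suppose $V-\varphi$ has a strict local maximum at $x$ and $f_\varphi(x)>0$. Take $\eta$ equal to $1$ near $x$ and with small support. Then $V/\varphi<1-\epsilon$ on $\supp\nabla\eta$ for some $\epsilon>0$. Choose $g\geq0$ supported in $(1-\epsilon,1)$ with $\int g=1$. For the pair $(V^j,\varphi)$, \eqref{eq:Kato} gives
\[\int\eta\,\Psi(V^j/\varphi)f_\varphi\leq\int\eta\,d\MM^j+\int Y_g^j\cdot\nabla\eta.\]
The right side tends to $0$, while the left side has a positive limit because $\Psi(1)>0$. This is a contradiction. If $V-\varphi$ has a strict local minimum at $x$ and $f_\varphi(x)<0$, the pair $(\varphi,V^j)$ gives
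\[\int\eta\,\Phi'(\varphi/V^j)|f_\varphi|\leq\int Y_g^j\cdot\nabla\eta\to0,\]
again a contradiction. So $V$ is a viscosity solution of \eqref{eq:Viscosity} with $f=0$ outside $S$. By Lemma \ref{lma:Gradient} it is locally Lipschitz there.

\emph{The vector field.} Let $\eta$ be supported outside $S$, and take $T>\sup_{\supp\eta}V$. Apply \eqref{eq:Test} to $V^j$ with $\chi(t)=\min(t,T)$. The left side is $\frac12\int\eta|\nabla\min(V^j,T)^2|$, which is lower semicontinuous. Hence
\[\int\eta V|\nabla V|\leq\int V^2\nu\cdot\nabla\eta=-\int\eta V\,\nu\cdot\nabla V,\]
where we used $\dv(V\nu)=0$. As $|\nu|\leq1$, it follows that $\nu\cdot\nabla V=-|\nabla V|$ a.e.
\end{proof}

\section{Uniqueness of Self-Expanders}

\begin{theorem}\label{thm:Comparison}
Let $V_1,V_2$ be pure potentials with $\MM_1\leq\MM_2$. Then $V_1\leq V_2$. In particular, if two self-expanders with the same $\gamma<n$ satisfy $\mm_{\Sigma_1}\leq\mm_{\Sigma_2}$, then $\Sigma_2$ encloses $\Sigma_1$. If their measures at infinity are equal, then $\Sigma_1=\Sigma_2$.
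\end{theorem}

The statements about self-expanders follow from the first one and Theorem \ref{thm:Structure}.

\subsection{Outline of the proof}
By \eqref{eq:TwoSided} we have $V_1\leq CV_2$, so $Z_1\subset Z_2$. By Lemma \ref{lma:Kato}, $\dv Y_g=\sigma_g-\DD_g$ for $g\geq0$. One can think of $\sigma_g$ as the excess flux which leaves $Z_1$ through the region where $Q$ is large. The key step is to prove that
\begin{equation}\label{eq:Key}
\sigma_g=0\quad\text{for every }g\geq0\text{ supported in }(1,\infty).
\end{equation}
If this fails, then $\MM_1\leq\MM_2$ forces a compensating flux through a region where $Q$ is smaller. We blow up at a point where both fluxes have positive density, and obtain a limit quotient $\bar Q$. We show that $\bar Q$ oscillates so much at every point of the support of the limit measure that this support is $\Hm^n$-null. Away from the support, a first variation argument shows that $\bar Q$ is locally constant. These two facts are incompatible.

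\subsection{The blow-up}
Suppose $\sigma:=\sigma_{g_+}\neq0$, where $g_+\geq0$ has integral $1$ and is supported in $[b_0,\infty)$ with $b_0>1$. Fix $1<a_0<a<b<b_0$, and $g_-\geq0$ with integral $1$ supported in $(1,a_0)$. Put $\bar\lambda=\int\lambda g_-(\lambda)\,d\lambda>1$ and
\[W=\int g_-(\lambda)(\lambda X_2-X_1)1_{\{Q<\lambda\}}\,d\lambda=Y_{g_-}+\bar\lambda X_2-X_1.\]
Since $\sigma_{g_-}\geq0$ and $\MM_1\leq\MM_2$, we have
\begin{equation}\label{eq:W}
|W|\leq2a_0V_21_{\{Q<a_0\}},\qquad\dv W\geq(\bar\lambda-1)\MM_2-\DD_{g_-}.
\end{equation}

By Lemma \ref{lma:Kato}, the measures $\DD_k=V_1e1_{\{1/k\leq Q\leq k\}}dx$, $k\in\mathbb N$, are locally finite. They are singular with respect to $\MM_2$, which is concentrated on the null set $Z_2$. Also $0\leq\sigma\leq2\MM_2$. By the Lebesgue--Besicovitch differentiation theorem, there are $x_0\in Z_2$ and $\kappa>0$ such that, for every $k$,
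\begin{equation}\label{eq:Typical}
|\sigma-\kappa\MM_2|(B_r(x_0))+\DD_k(B_r(x_0))=o\big(\MM_2(B_r(x_0))\big)\quad\text{as }r\to0.
\end{equation}
Let $h(r)=r^{-n}\MM_2(B_r(x_0))$. By \eqref{eq:Harnack}, $h$ is bounded on $[t,\infty)$ for each $t>0$. By \eqref{eq:TwoSided}, it is unbounded on $(0,\infty)$. So there are $r_j\to0$ with $h(r_j)\geq\frac12\sup_{r\geq r_j}h(r)$. Define pure potentials
\[V_i^j(y)=V_i(x_0+r_jy)/h(r_j),\qquad\nu_i^j(y)=\nu_i(x_0+r_jy).\]
The measures $\MM_i^j$, $\sigma^j$ and $\DD_k^j$ of this pair are the original ones, dilated and divided by $\MM_2(B_{r_j}(x_0))$. Thus $\MM_2^j(B_1(0))=1$ and $\MM_2^j(B_R(0))\leq2R^n$ for $R\geq1$. By \eqref{eq:Typical},
\begin{equation}\label{eq:Small}
\sigma^j-\kappa\MM_2^j\to0\quad\text{and}\quad\DD_k^j\to0\quad\text{locally in total variation}.
\end{equation}
Each $\DD_g$ is bounded by a multiple of some $\DD_k$. The same is true for the reversed pair $(V_2,V_1)$. Hence the hypothesis on $(\dv Y_g^j)^-$ in Lemma \ref{lma:DG}(b) holds on every ball, for both $(V_1^j,V_2^j)$ and $(V_2^j,V_1^j)$.

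By \eqref{eq:Upper}, $\inf_{B_1(0)}V_i^j$ is bounded. It is bounded away from $0$ by \eqref{eq:Harnack}, since $\MM_i^j\geq\sigma^j/2$. So Lemma \ref{lma:Compact} provides limits $\bar V_i$, $\bar\nu_i$ and $\bar\MM_i$, with $\bar\MM_1\leq\bar\MM_2\neq0$. Put $\bar Q=\bar V_1/\bar V_2$ and $S=\supp\bar\MM_2$. Then $S\neq\emptyset$ and $\log\bar Q\in BV_\loc$.

\subsection{Behavior on $S$}

\begin{lemma}\label{lma:Thick}
There is $\varepsilon_0>0$ such that for all $y\in S$ and $t>0$,
\[|B_t(y)\cap\{\bar Q\geq b\}|\geq\varepsilon_0t^{n+1}\quad\text{and}\quad|B_t(y)\cap\{\bar Q\leq a\}|\geq\varepsilon_0t^{n+1}.\]
\end{lemma}

\begin{proof}
Suppose the first inequality fails. Along a subsequence, $\inf_{B_t(y)}V_1^j\to m\in(0,\infty)$. By \eqref{eq:Harnack},
\[\limsup_j\int_{B_t(y)\cap\{Q^j>b\}}V_1^j\leq C\varepsilon_0^{1/(n+1)}m\,t^{n+1}.\]
If $\varepsilon_0$ is small, Lemma \ref{lma:DG}(b) applies with $s=m/3$, $\lambda=b$ and $\lambda'=b_0$. It shows that $\int_{B_{t/2}(y)\cap\{Q^j>b_0\}}V_1^j\to0$. Hence $Y_{g_+}^j\to0$ in $L^1(B_{t/2}(y))$. But \eqref{eq:Small} gives $\dv Y_{g_+}^j\rightharpoonup\kappa\bar\MM_2$, which contradicts $y\in S$.

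If the second inequality fails, apply the same argument to the reversed pair with $\lambda=1/a$ and $\lambda'=1/a_0$. We get $\int_{B_{t/2}(y)\cap\{Q^j<a_0\}}V_2^j\to0$. By \eqref{eq:W} and \eqref{eq:Small}, $W^j\to0$ in $L^1(B_{t/2}(y))$ and hence $\bar\MM_2(B_{t/2}(y))=0$, again a contradiction.
\end{proof}

\begin{lemma}\label{lma:Null}
$\Hm^n(S)=0$.
\end{lemma}

\begin{proof}
Choose a non-zero $\Phi\geq0$ in $C_c^\infty((a,b))$, with support $J$, and put $G(t)=\int_0^t\Phi(\lambda)\lambda^{-1}d\lambda$. Let $y\in S$. By the Poincar\'e inequality and Lemma \ref{lma:Strip},
\[\inf_{c\in\R}\int_{B_t(y)}|G(Q^j)-c|\leq C\,|B_{2t}(y)\cap\{Q^j\in J\}|+Ct\int_{B_{2t}(y)\cap\{Q^j\in J\}}e^j.\]
The last term tends to $0$, by \eqref{eq:Small} and the local lower bound on $V_1^j$. The function $G$ vanishes on $(0,a]$ and is a positive constant on $[b,\infty)$. Letting $j\to\infty$ and using Lemma \ref{lma:Thick}, we obtain $|B_{2t}(y)\cap\{\bar Q\in J\}|\geq\varepsilon_1t^{n+1}$ with $\varepsilon_1>0$ independent of $t$.

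So the preimages under $\log\bar Q$ of three disjoint closed sets all have positive lower density at $y$. Therefore $y$ is neither a point of approximate continuity nor an approximate jump point of $\log\bar Q$. By the Federer--Vol'pert theorem \cite[Theorem 3.78]{AFP}, $\Hm^n$-almost every point is of one of these two types for a $BV_\loc$ function on $\R^{n+1}$.
\end{proof}

\subsection{Behavior away from $S$}

\begin{lemma}\label{lma:Constant}
$\bar Q$ is locally constant in $\R^{n+1}\setminus S$.
\end{lemma}

\begin{proof}
We work in $\R^{n+1}\setminus S$. By Lemma \ref{lma:Compact}, the functions $u_i=\log\bar V_i$ are locally Lipschitz, with $\nabla u_i=-|\nabla u_i|\bar\nu_i$ and $\dv\bar\nu_i=|\nabla u_i|$. For every $g\geq0$, the fields $Y_g^j$ converge weakly to the field $\bar Y_g$ of the limit pair. Their divergences tend to $0$, by Lemma \ref{lma:Kato} and \eqref{eq:Small}. So $\dv\bar Y_g=0$, and \eqref{eq:Kato} for the limit pair gives $\bar e=0$ a.e. This means that $\bar\nu_1=\bar\nu_2$ wherever one of the gradients is non-zero. Hence
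\begin{equation}\label{eq:Cross}
\nabla u_k=-|\nabla u_k|\,\bar\nu_i\quad\text{a.e., for all }i,k\in\{1,2\}.
\end{equation}

Let $u=u_k$, let $\xi$ be a smooth vector field with compact support outside $S$, and put $u^t(x)=u(x+t\xi(x))$. By \eqref{eq:Cross}, for small $t$ and $i=1,2$,
\[\int\big(|\nabla u^t|-|\nabla u|\big)\geq-\int\bar\nu_i\cdot\nabla(u^t-u)=\int(u^t-u)|\nabla u_i|.\]
Both sides vanish at $t=0$ and are differentiable there. For the left side this follows by a change of variables, and for the right side from the Lipschitz bound. So their derivatives at $t=0$ agree. The left side does not involve $i$, and therefore
\[\int\xi\cdot\nabla u_k\,\big(|\nabla u_1|-|\nabla u_2|\big)=0\qquad(k=1,2).\]
As $\xi$ is arbitrary, $|\nabla u_1|=|\nabla u_2|$ a.e. By \eqref{eq:Cross}, $\nabla u_1=\nabla u_2$.
\end{proof}

\subsection{Conclusion of the proof}
The complement of a closed $\Hm^n$-null set in $\R^{n+1}$ is connected. So $\bar Q$ is a.e. constant, by Lemmas \ref{lma:Null} and \ref{lma:Constant}. This contradicts Lemma \ref{lma:Thick}, since $S\neq\emptyset$, and proves \eqref{eq:Key}.

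Now fix $\lambda>1$ and $s>0$. By \eqref{eq:Key}, the constant sequence $(V_1,V_2)$ satisfies hypothesis (a) of Lemma \ref{lma:DG} on every ball. Since $\inf V_1=0$, \eqref{eq:Harnack} gives $I(r,s,\lambda)=o(r^{n+1})$ as $r\to\infty$. Hence $I(r/2,2s,\lambda^2)=0$ for all large $r$. Letting $r\to\infty$, $s\to0$ and $\lambda\to1$, we conclude that $V_1\leq V_2$ a.e., and so everywhere. This proves Theorem \ref{thm:Comparison}.\qed

\section{Existence of Self-Expanders}

\begin{theorem}\label{thm:Existence}
Let $\gamma\in(0,n)$ and let $\mm$ be admissible. Then there is a self-expander $\Sigma$ with $\mm_\Sigma=\mm$.
\end{theorem}

\begin{proof}
Put $K=\supp\mm$ and $\Omega=\Sp^n\setminus K$. For any $L$, each point of $K$ is the center of a ball with $\mm(B_r)\geq Lr^{n-1}$. Vitali's covering lemma gives a cover of $K$ by balls with $\sum r^{n-1}\leq C\mm(\Sp^n)/L$. Hence $\Hm^{n-1}(K)=0$, and $\Omega$ is connected and has full measure.

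We first solve the problem for a measure $f\,d\theta$, with $f$ smooth and positive. For $V$ as in \eqref{eq:V} we have $\nu=(\theta-\nabla w)/v$, where $v=\sqrt{1+|\nabla w|^2}$. The equation $\dv(V\nu)=(n-\gamma)|x|^{-\gamma-1}f\circ\pi$ says that $V$ has measure $\widehat{f\,d\theta}$. By direct computation it is equivalent to
\begin{equation}\label{eq:Sphere}
-\dv\Big(\frac{\nabla w}v\Big)+\frac nv-\gamma v=(n-\gamma)fe^{-\gamma w}\quad\text{on }\Sp^n.
\end{equation}
We use the continuity method along $(1-t)+tf$, starting from $w=0$. The linearized operator has positive zeroth order coefficient, so it is invertible. At the extrema of $w$ we find $\min f\leq e^{\gamma w}\leq\max f$. Lemma \ref{lma:Gradient}, applied to $V$ on small balls centered on $\Sp^n$, then bounds $|\nabla w|$. So the equation is uniformly elliptic, and the interior $C^{1,\alpha}$ and Schauder estimates \cite[Chapters 13 and 6]{GT} bound all derivatives. Hence \eqref{eq:Sphere} has a smooth solution.

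By mollifying $\mm$ and adding small constants, choose smooth $f_k>0$ with $f_k\,d\theta\rightharpoonup\mm$ and $f_k\to0$ in $C^\infty_\loc(\Omega)$. Let $w_k$ be the corresponding solutions and $V_k$ their potentials. By \eqref{eq:TwoSided} and \eqref{eq:Maximal},
\[C^{-1}\mathcal M(f_k\,d\theta)\leq e^{\gamma w_k}\leq C\mathcal M(f_k\,d\theta).\]
So the $w_k$ are locally uniformly bounded in $\Omega$. By Lemma \ref{lma:Gradient} and the interior estimates, a subsequence converges in $C^\infty_\loc(\Omega)$ to a solution $w$ of \eqref{eq:Sphere} with $f=0$. The lower bound passes to the limit and gives $e^{\gamma w}\geq C^{-1}\mathcal M\mm$. Since $\mathcal M\mm$ is lower semicontinuous and infinite on $K$, we have $w\to+\infty$ at $K$. Thus the radial graph $\Sigma$ of $w$ is a connected, properly embedded self-expander.

The fields $X_k$ converge a.e. to the field $X$ of $V_\Sigma$, and they are locally equi-integrable by \eqref{eq:Harnack}. Therefore $\dv X=\lim\widehat{f_k\,d\theta}=\widehat\mm$, that is, $\mm_\Sigma=\mm$.
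\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Main}]
By Theorem \ref{thm:Structure} and the first paragraph of the last proof, the set of asymptotic directions of $\Sigma$ is $\supp\mm_\Sigma$, and it is $\Hm^{n-1}$-null. Conversely, let $K\neq\emptyset$ be closed and $\Hm^{n-1}$-null. For each $j$, cover $K$ by finitely many balls $B_{r_{ij}}(\theta_{ij})$ with $\theta_{ij}\in K$ and $\sum_ir_{ij}^{n-1}\leq4^{-j}$. The finite measure $\mm=\sum_{i,j}2^jr_{ij}^{n-1}\delta_{\theta_{ij}}$ has support $K$, and $\mathcal M\mm\geq2^j$ on $K$ for every $j$. So it is admissible, and (1) follows from Theorem \ref{thm:Existence}.

Part (2) follows from uniqueness, since $\mm_{A\Sigma}=A_*\mm_\Sigma$ for $A\in O(n+1)$. For (3), a closed set $K\subset\Sp^2$ with $\Hm^1(K)=0$ is totally disconnected, so the ends of the planar domain $\Sp^2\setminus K$ are the points of $K$. If there is one end, $\mm_\Sigma$ is a point mass. The last assertion then follows from (2), uniqueness, and $\mm_{\lambda\Sigma}=\lambda^\gamma\mm_\Sigma$.
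\end{proof}

\section{Convergence of Non-Compact Flows to Self-Expanders}

Let $\Sigma_t=\partial E_t$, $t\geq0$, be a solution of \eqref{eq:Flow}, where the $E_t$ are smooth closed domains. We say that it \emph{fills the exterior of $\Sigma_0$} if there is a smooth function $u\geq0$ on $\R^{n+1}\setminus\operatorname{int}E_0$, with $\nabla u\neq0$, such that $\Sigma_t=\{u=t\}\neq\emptyset$ and $E_t=E_0\cup\{u\leq t\}$ for all $t\geq0$.

\begin{theorem}\label{thm:Convergence}
Let $\Sigma_t=\partial E_t$ fill the exterior of $\Sigma_0$. Suppose that, for some $\gamma\in(0,n)$, the measure at infinity $\mm$ of $\Sigma_0$ exists and is admissible. Let $\Sigma$ be the self-expander with $\mm_\Sigma=\mm$. Then, as $t\to\infty$, the domains $e^{-t/\gamma}E_t$ converge in $L^1_\loc$ to the region enclosed by $\Sigma$, and the area measures of $e^{-t/\gamma}\Sigma_t$ converge weakly to that of $\Sigma$.

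If all asymptotic directions of $\Sigma_0$ lie in $\supp\mm$, then $e^{-t/\gamma}\Sigma_t\to\Sigma$ locally in $C^{1,\alpha}$, for every $\alpha\in(0,1)$.
\end{theorem}

\begin{proof}
Put $V=e^{-u}$ and $\nu=\nabla u/|\nabla u|$ outside $E_0$, and $V=1$ and $\nu=0$ on $E_0$. Since $|\nabla u|=H$, this is a potential whose measure is the area measure of $\Sigma_0$, and $\inf V=0$. For $R>1$ let $V_R(x)=R^\gamma V(Rx)$. If $R=e^{t/\gamma}$, then $\{V_R\geq1\}=e^{-t/\gamma}E_t$. The measure $\MM_R$ of $V_R$ is $R^\gamma$ times the area measure of $R^{-1}\Sigma_0$. By \eqref{eq:Measure}, $\MM_R\rightharpoonup\widehat\mm$ as $R\to\infty$, and $\MM_R(B_r(0))\leq Cr^{n-\gamma}$ for $r\geq1$. Hence \eqref{eq:Upper} gives
\begin{equation}\label{eq:Decay}
\inf_{B_r(0)}V_R\leq Cr^{-\gamma}\quad\text{for }r\geq1,
\end{equation}
and \eqref{eq:Harnack} bounds $\inf_{B_1(0)}V_R$ away from $0$ for large $R$.

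Along any sequence $R\to\infty$, Lemma \ref{lma:Compact} provides a subsequential limit $(\bar V,\bar\nu)$ with measure $\widehat\mm$. It is locally Lipschitz outside the null set $S=\supp\widehat\mm$. By \eqref{eq:Harnack}, for every ball,
\begin{equation}\label{eq:Lower}
\liminf_{R\to\infty}\,\inf_{B_r(y)}V_R\geq C^{-1}r^{-n}\,\widehat\mm(B_r(y)).
\end{equation}
By admissibility and \eqref{eq:Maximal}, $M\widehat\mm=\infty$ on $S\setminus\{0\}$, and the same holds at $0$ because $\gamma>0$. So $\bar V\to\infty$ at $S$, and we extend it continuously by $\infty$. By \eqref{eq:Decay} and \eqref{eq:Harnack}, $\inf\bar V=0$. Thus $\bar V$ is a pure potential with measure $\widehat\mm$, and Theorem \ref{thm:Comparison} gives $\bar V=V_\Sigma$. As $\nabla V_\Sigma\neq0$, the vector fields agree as well.

It follows that $V_R\to V_\Sigma$ in $L^1_\loc$, with weak convergence of the vector fields. Since $|\{V_\Sigma=1\}|=0$, the domains converge. The area measures converge by \eqref{eq:Area} with $\tau=1$, which holds for both $V_R$ and $V_\Sigma$.

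Under the additional hypothesis, any compact set disjoint from $S$ stays at a definite distance from $R^{-1}\Sigma_0$ for large $R$. By \eqref{eq:TwoSided}, $V_R$ is uniformly bounded on such a set, which therefore lies outside $R^{-1}E_0$. By Lemma \ref{lma:Gradient}, $|\nabla\log V_R|$ is locally uniformly bounded outside $S$. By \eqref{eq:Lower}, each point of $S$ has a neighborhood on which $V_R>1$ for large $R$. Hence the hypersurfaces $\{V_R=1\}$ have locally uniformly bounded mean curvature. Their area measures converge to that of the smooth hypersurface $\Sigma$ with multiplicity one. Under these two conditions, Allard's regularity theorem \cite{All} gives local graphical convergence in $C^{1,\alpha}$.
\end{proof}

\begin{remark}
A smooth solution by entire graphs, defined for all $t\geq0$, fills the exterior of $\Sigma_0$, as one sees by comparison with spheres expanding from inside $E_0$. Suppose that $\Sigma_0$ is the graph of a convex function asymptotic to $c|x|^p$ on $\R^n$, with $c>0$ and $p>1$. Its area in $B_R(0)$ is asymptotic to a multiple of $R^{1+(n-1)/p}$. So Theorem \ref{thm:Convergence} applies with $\gamma=(n-1)(1-1/p)$ and $\mm$ a point mass. In particular, smooth solutions of the kind studied in \cite{DH,CD} with such initial data converge after rescaling to a rotationally symmetric self-expander.
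\end{remark}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Ba} G. Barles, \emph{A weak Bernstein method for fully nonlinear elliptic equations}, Differential Integral Equations \textbf{4} (1991), 241--262.

\bibitem{CLP} I. Capuzzo Dolcetta, F. Leoni and A. Porretta, \emph{H\"older estimates for degenerate elliptic equations with coercive Hamiltonians}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4511--4536.

\bibitem{CL} I. Castro and A.~M. Lerma, \emph{Homothetic solitons for the inverse mean curvature flow}, arXiv:1511.03826.

\bibitem{CD} B. Choi and P. Daskalopoulos, \emph{Evolution of non-compact hypersurfaces by inverse mean curvature}, arXiv:1811.04594.

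\bibitem{CCF} T.-K.~A. Chow, K.-W. Chow and F.~T.-H. Fong, \emph{Self-expanders to inverse curvature flows by homogeneous functions}, arXiv:1701.03995.

\bibitem{CIL} M.~G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{DH} P. Daskalopoulos and G. Huisken, \emph{Inverse mean curvature evolution of entire graphs}, arXiv:1709.06665.

\bibitem{DFL} G. Drugan, F.~T.-H. Fong and H. Lee, \emph{Rotational symmetry of self-expanders to the inverse mean curvature flow with cylindrical ends}, arXiv:1608.02137.

\bibitem{DLW} G. Drugan, H. Lee and G. Wheeler, \emph{Solitons for the inverse mean curvature flow}, Pacific J. Math. \textbf{284} (2016), 309--326.

\bibitem{Ev} G.~C. Evans, \emph{Potentials and positively infinite singularities of harmonic functions}, Monatsh. Math. Phys. \textbf{43} (1936), 419--424.

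\bibitem{G} C. Gerhardt, \emph{Flow of nonconvex hypersurfaces into spheres}, J. Differential Geom. \textbf{32} (1990), 299--314.

\bibitem{GT} D. Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Hui1} K.~M. Hui, \emph{Existence of self-similar solution of the inverse mean curvature flow}, arXiv:1801.08250.

\bibitem{Hui2} K.~M. Hui, \emph{Existence of hypercylinder expanders of the inverse mean curvature flow}, arXiv:1803.07425.

\bibitem{HI97} G. Huisken and T. Ilmanen, \emph{A note on the inverse mean curvature flow}, Proceedings of the Workshop on Nonlinear Partial Differential Equations, Saitama University, 1997.

\bibitem{HI01} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{KM} T. Kilpel\"ainen and J. Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. \textbf{172} (1994), 137--161.

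\bibitem{KLP} K.-K. Kwong, H. Lee and J. Pyo, \emph{Weighted Hsiung--Minkowski formulas and rigidity of umbilical hypersurfaces}, Math. Res. Lett. \textbf{25} (2018), 597--616.

\bibitem{LS} M. Latorre and S. Segura de Le\'on, \emph{Existence and comparison results for an elliptic equation involving the $1$-Laplacian and $L^1$-data}, arXiv:1607.06653.

\bibitem{Mo} R. Moser, \emph{The inverse mean curvature flow and $p$-harmonic functions}, J. Eur. Math. Soc. \textbf{9} (2007), 77--83.

\bibitem{U} J. Urbas, \emph{On the expansion of starshaped hypersurfaces by symmetric functions of their principal curvatures}, Math. Z. \textbf{205} (1990), 355--372.

\end{thebibliography}
\end{document}
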